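# Tight quasi-polynomial hardness of approximate Nash equilibria in anonymous games

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $k$, an $\varepsilon$-Nash equilibrium of a $k$-strategy anonymous game can be found in time $\mathrm{poly}(n)\exp(O(\log^k(1/\varepsilon)))$ by searching a cover of sums of independent random variables. We prove that the exponent $k$ is optimal for every $k\ge2$, assuming the Exponential Time Hypothesis for PPAD. In particular, under this hypothesis there is no fully polynomial-time approximation scheme, even for two strategies, and $\varepsilon=1/n$ is the threshold of polynomial-time approximability. For $k\geq 3$ the reduction also matches the $\log\log(1/\varepsilon)$ factors in the best known algorithm.

## 1. Introduction

In an *anonymous game*, $n$ players share a set of $k$ strategies. Each player has her own payoff function with values in $[0,1]$. It depends on her strategy and on how many other players choose each strategy. The input $G$ consists of explicit rational payoff tables, and $|G|$ denotes its length. Throughout, $k$ is fixed.

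A mixed profile is an *$\varepsilon$-Nash equilibrium* if no player gains more than $\varepsilon$ by deviating. It is *$\varepsilon$-well-supported* if every strategy used with positive probability is within $\varepsilon$ of a best response.

### 1.1 Previous results

Daskalakis and Papadimitriou [DP15] gave the first polynomial-time approximation schemes. The best known running times are due to Diakonikolas, Kane and Stewart:

- $\mathrm{poly}(|G|)\cdot(1/\varepsilon)^{O(\log(1/\varepsilon))}$ for $k=2$ [DKS16a];
- $\mathrm{poly}(|G|)\cdot(1/\varepsilon)^{O((\log(1/\varepsilon)/\log\log(1/\varepsilon))^{k-1})}$ for $k\ge3$ [DKS16b]; see also [DDKT16].

Both algorithms enumerate a cover of the possible distributions of the strategy counts. The same papers show that the covers cannot be made smaller. This limits one method, and leaves open whether a fully polynomial-time approximation scheme (FPTAS) exists.

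Cheng, Diakonikolas and Stewart [CDS17] reach accuracy $n^{-1+\delta}$ in polynomial time. They show that reaching $n^{-1-\delta}$ would give an FPTAS, and conjecture that quasi-polynomial time is necessary for $\varepsilon=n^{-c}$, for some constant $c>1$.

For exponentially small $\varepsilon$, Chen, Durfee and Orfanou [CDO15] proved PPAD-completeness with seven strategies. Liu [Liu26] recently proved it with two. (Our comparison is with the first version of [Liu26]; we have not examined its retitled revision.) In those reductions $1/\varepsilon$ is at least exponential in the size of the source instance, so they do not exclude an FPTAS.

### 1.2 New results

An instance of the PPAD-complete problem End-of-Line consists of fan-in-two circuits $S,P:\{0,1\}^\ell\to\{0,1\}^\ell$ with $P(0)=0\ne S(0)$. A solution is a $u$ with $P(S(u))\ne u$, or a $u\neq0$ with $S(P(u))\ne u$. The *size* $s$ is $\ell$ plus the number of gates.

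**Theorem 1.** Fix $k\ge2$. There is a deterministic reduction from End-of-Line instances of size $s$ to pairs $(G,\varepsilon)$, where $G$ is a $k$-strategy anonymous game. Its running time, $|G|$ and $1/\varepsilon$ are all at most
$$\exp\big(O(s^{1/k}(\log s)^{1-1/k})\big).$$
From any rational $\varepsilon$-Nash equilibrium of $G$, a solution of the instance can be computed in time polynomial in this bound and in the length of the equilibrium.

Theorem 1 is unconditional. To deduce lower bounds we use a weak form of the Exponential Time Hypothesis for PPAD [BPR16, Rub16].

**Hypothesis.** For no $\gamma>0$ can End-of-Line be solved in time $2^{O(s^{1-\gamma})}$.

**Corollary 2.** Assume the Hypothesis, and fix $k\ge2$ and $\gamma,\delta>0$. For $k$-strategy anonymous games:

1. An $\varepsilon$-Nash equilibrium cannot be computed in time $\mathrm{poly}(|G|)\exp(O(\log^{k-\gamma}(1/\varepsilon)))$. In particular there is no FPTAS, even for $k=2$.
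2. An $n^{-1-\delta}$-Nash equilibrium cannot be computed in time $\mathrm{poly}(|G|)\exp(O(\log^{k-\gamma}n))$.

Under the Hypothesis, part 2 proves the conjecture of [CDS17] for every $c>1$, with the optimal exponent.

**Corollary 3.**

1. Suppose that, for some $k\geq2$, an $\varepsilon$-Nash equilibrium can be computed in time $\mathrm{poly}(|G|)\cdot(1/\varepsilon)^{o((\log(1/\varepsilon)/\log\log(1/\varepsilon))^{k-1})}$. Then End-of-Line can be solved in time $2^{o(s)}$.
2. If there is an FPTAS for every fixed $k$, then every problem in PPAD can be solved in time $2^{O(N^\delta)}$ on inputs of length $N$, for every $\delta>0$.

Thus, for $k\ge3$, any superconstant improvement of the exponent in [DKS16b] gives a $2^{o(s)}$ algorithm for End-of-Line. For $k=2$, a factor $\log\log(1/\varepsilon)$ remains between our bound and the exponent in [DKS16a].

### 1.3 Outline of the proof

Let $p_i\in\mathbb R^{k-1}$ list player $i$'s probabilities for all strategies but one. A profile is summarized by the polynomial $F(t)=\prod_i(1+p_i\cdot t)$. At accuracy $d^{-O(d)}$, payoffs can resolve about $d^{k-1}$ coefficients of $F$, each to about $d\log d$ bits. The reduction uses all $d^k\log d$ of these bits, up to a constant factor.

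- Section 3 packs End-of-Line into a system $f(x)\approx0$ in about $d^{k-1}$ real variables. Each equation is a sum of terms of bounded arity.
- Section 4 builds games in which $p_i$ is the positive part of a prescribed linear function of $F/(1+p_i\cdot t)$.
- Section 5 adds players who broadcast a vector $x$ computed from $F$, together with its coordinatewise square.
- Section 6 turns each term of $f$ into a large table of players, few of whom are active at any given $x$. The power sums of their probabilities encode $f(x)$.

Section 7 closes the loop by taking $x$ to be a large multiple of the deviation of the low-degree coefficients from target values.

Several ingredients have precedents. Reading parameters from a generating polynomial or from its moments underlies the cover lower bounds of [DKS16a, DKS16b]. Separated probability scales are used in [CDO15, Liu26], and interpolation in [Liu26]. Section 3 draws on reversible computation [Ben73], path embeddings [HPV89] and local versions of End-of-Line [Rub16].

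## 2. Conventions

Put $m=k-1$, and name the strategies $0,1,\dots,m$. The construction has one growing integer parameter $d$. A quantity is **moderate** if it is at most $d^{O(d)}$. Implied constants may depend on $k$ and on constants chosen earlier, but never on $d$ or on the instance. We make finitely many such choices and assume that $d$ is large in terms of them. We write $x=y\pm\delta$ for $|x-y|\le\delta$, and $x_+=\max(x,0)$.

For a power series $P=\sum_\gamma P_\gamma t^\gamma$ in $t=(t_1,\dots,t_m)$ and $R\ge1$, let
$$\|P\|_R=\sum_\gamma|P_\gamma|R^{|\gamma|},\qquad \|P\|=\|P\|_1 .$$
These norms are submultiplicative. The part of $P$ of degree at least $D$ has norm $\|\cdot\|$ at most $R^{-D}\|P\|_R$. The *mass* of a family of vectors $p_i\ge0$ is $\mu=\sum_i|p_i|_1$. We have
$$\Big\|\prod_i(1+p_i\cdot t)\Big\|_R\le e^{R\mu},\qquad\text{and}\qquad \Big\|\prod_i(1+p_i\cdot t)^{-1}\Big\|\le2\ \text{ if }\mu\le\tfrac12. \tag{1}$$
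A subscript $-i$ on such a product deletes the factor of player $i$.

A linear map from power series to polynomials, vectors or scalars is **tame** if:

- it reads and writes only coefficients of degree $O(d)$;
- its $\ell_1$ operator norm is moderate;
- its matrix is rational and computable in time $d^{O(1)}$.

Compositions of boundedly many tame maps are tame.

## 3. A system of equations with few variables

The notation introduced in the proof of Proposition 4 is local to this section.

**Proposition 4.** There is an absolute even constant $r$ with the following property. Given an End-of-Line instance of size $s$ and an integer $b\ge1$, one can construct $N=O(1+s/b)$, an integer $B=O(s2^b)$, and $f:\mathbb R^N\to\mathbb R^N$ such that:

1. Each $f_j$ is a sum of *terms*, with $O(s^2)$ terms in total. Each term depends on at most $r$ coordinates, takes values in $[-2,2]$, is $O(1)$-Lipschitz, and can be evaluated at a rational point in time polynomial in $s$, $b$ and the length of the point.
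2. If $x_j\ge B$ then $f_j(x)\le-1$. If $x_j\le-B$ then $f_j(x)\ge1$.
3. From any rational $x$ with $\|f(x)\|_\infty<1$, a solution can be computed in polynomial time.

### 3.1 A reversible computation on words

Add a vertex $*$. Put $S'(*)=0$ and $P'(0)=*$, and let $S',P'$ otherwise agree with $S,P$ on $\{0,1\}^\ell$. Any $u$ with $P'(S'(u))\ne u$ solves the original instance. So does any $v\in\{0,1\}^\ell$ with $S'(P'(v))\ne v$. Encode $u$ by the label $(0,u)$ and $*$ by $(1,0^\ell)$, and call the first bit the *marker*.

A configuration consists of a label register $U$, an $\ell$-bit register $V$, and one bit for each gate of $S'$ and $P'$. An instruction XORs one bit with a function of at most two other bits. Consider two programs, each started with all non-input bits equal to zero.

- Program I takes a label $U$, evaluates the gates of $S'$ on $U$, copies the result into $V$, and evaluates the gates of $P'$ on $V$.
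- Program II takes $V$, evaluates the gates of $P'$ on $V$, copies the result into $U$, and evaluates the gates of $S'$ on $U$.

A configuration that is final for exactly one of the two programs yields a solution.

Our instruction sequence is Program I, then a pause, then Program II in reverse. It ends by copying $V$ into the last $\ell$ bits of $U$ and XORing those bits back into $V$. A configuration is *legal* at a time before the pause if it arises from an input of Program I. It is legal at a time after the pause if it arises from a final configuration of Program II. At each time, legality is a conjunction of $O(s)$ constraints on at most three bits: written bits have their defining values, unwritten or erased bits are zero, and the input label is valid.

Pack the bits into $O(1+s/b)$ words of $b$ bits, constraining unused bits to be zero. Give the marker its own word, with index $z$, and add a scratch word $e$, normally zero. An instruction is an involution $g$ that changes one word $j$. Perform it in three moves:

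1. Change $e$ from $0$ to $w_j$.
2. Change $w_j$ from $e$ to $g(w[j\leftarrow e])_j$.
3. Change $e$ from $g(w)_j$ to $0$.

In each move, the old and new values are functions of boundedly many *other* words.

Multiply all word values by $100$, and call a vector with entries in $\{0,100,\dots,100(2^b-1)\}$ a *state*. We have obtained sets of legal states $C_0,\dots,C_T$ with $T=O(s)$, each defined by $O(s)$ constraints of bounded arity. With $t^*$ the index of the pause, they satisfy:

- **(P1)** For $t\ne t^*$ there are a coordinate $j_t$ and functions $\alpha_t,\beta_t$ of boundedly many other coordinates. Every $w\in C_{t-1}$ has $w_{j_t}=\alpha_t(w)$, and replacing this entry by $\beta_t(w)$ is a bijection from $C_{t-1}$ to $C_t$.
- **(P2)** A state in exactly one of $C_{t^*-1}$ and $C_{t^*}$ yields a solution. Call it a *solution state*.
- **(P3)** $C_0=C_T\cup\{w^*\}$, where $w^*_z=100$, and $w_z=0$ for all $w\in C_T$.

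Set $C_{-1}=C_0$.

### 3.2 The equations

We define the terms at integer points $x=(\theta,c,w)$ and extend them multilinearly on unit cubes. The pair $(\theta,c)$ is a clock. Distances are in $\ell_\infty$.

Put $H=100\cdot2^b$, and partition the clock plane into *stages*:
$$\Omega_{-1}=\{\theta<-2H\},\qquad \Omega_0=\{-2H\le\theta<0,\ c>-H\},$$
$$\Omega_t=\{(t-1)H\le\theta<tH,\ c>-H\}\quad(1\le t\le T),$$
and $\Omega_{T+1}$, the remainder.

Let $\bar w$ be the state obtained by rounding each coordinate of $w$ to the nearest allowed value. Define a *target* $\pi_t(x)$ for each stage, and an *entry state* $a_t(x)$ for $t\geq0$:

- $\pi_{-1}=w^*$.
- For $t\in\{0,t^*,T+1\}$, put $a_t=\pi_t=\bar w$.
- For the other $t$, both agree with $\bar w$ outside coordinate $j_t$. In that coordinate, $a_t$ equals $\alpha_t(\bar w)$ and $\pi_t$ equals $(1-\mu)\alpha_t(\bar w)+\mu\beta_t(\bar w)$. Here $\mu$ is $\theta/H-(t-1)$ clipped to $[0,1]$.

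Each target is $1$-Lipschitz in $\theta$. Also put
$$\rho(x)=\begin{cases}c&\text{if }w_z>50,\\ \max\{c,\ -c-2H,\ -\theta-H,\ \theta-(T+1)H\}&\text{otherwise.}\end{cases}$$
In the second case, $\rho$ vanishes exactly on the boundary of the rectangle $[-H,(T+1)H]\times[-2H,0]$. One lap of this rectangle follows one edge of the End-of-Line graph. The state $w^*$ enters along the line $c=0$.

The terms are as follows.

**Coordinate $w_j$.** There is one *steering term* for each stage $t$. It is *on* when the clock is within distance $1$ of $\Omega_t$, and then equals $\mathrm{sgn}(\pi_t(x)_j-w_j)$. Otherwise it is $0$.

**Coordinate $c$.** There is one term. It equals $-\mathrm{sgn}\,c$ if $\theta<-2H$ or $c\le-3H$, and $-\mathrm{sgn}\,\rho(x)$ otherwise.

**Coordinate $\theta$.** There is the constant term $1$, and there are *alarms*, which equal $-2$ when they fire and $0$ otherwise:

- (A0) fires if $\theta\ge(T+2)H$.
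- (A1) fires if $\theta\ge-2H-4$ and $|\rho(x)|>20$.
- (A2) For each $t\ge0$ and each $j$, one alarm fires if the clock is within distance $4$ of $\Omega_t$ and $|w_j-\pi_t(x)_j|>20$.
- (A3) For each $t\geq0$ and each constraint of $C_{t-1}$, one alarm fires if the clock is within distance $4$ of $\Omega_t$ and $a_t(x)$ violates that constraint.

Property 1 is immediate. On every unit cube, the steering terms of some stage are on at all corners. Since all targets have entries in $[0,H]$, property 2 follows from the definitions with $B=(T+4)H$.

### 3.3 Proof of property 3

Let $K$ be the set of corners of a unit cube containing a point where $\|f\|_\infty<1$. Then:

- **(F1)** Some alarm fires somewhere on $K$, but no alarm fires on all of $K$.
- **(F2)** The term for $c$ is neither identically $1$ nor identically $-1$ on $K$.
- **(F3)** No $w_j$ lies strictly above, or strictly below, the targets of all its steering terms that are on, throughout $K$.

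Fix a corner $x^0\in K$, and suppose that its rounding $\bar w$ is not a solution state. We show that no alarm fires on $K$, contradicting (F1).

First suppose that $x^0$ has $\theta<-2H-3$. Only the steering terms of stage $-1$ are on. By (F2) and (F3), $|c|\le1$ and $\|w-w^*\|_\infty\le1$ on $K$. Hence no alarm fires.

Otherwise, the clock of $x^0$ is within distance $3$ of some $\Omega_t$ with $t\ge0$.

*The words.* Apply (F1) to (A2). Every coordinate that does not move in stage $t$ has constant rounding on $K$. Hence $a_t$ is constant on $K$, $\pi_t$ varies by at most $1$, and $\|w-\pi_t\|_\infty\le22$ on $K$. Applying (F1) to (A3) gives $a_t\in C_{t-1}$.

*The clock.* By (F1) and (A1), $|\rho|\le20$ somewhere on $K$. There are three cases.

- If $1\le t\le T$, the last three entries of the maximum defining $\rho$ are at most $-H+4$. So $\rho=c$ on $K$.
- If $t=0$ and $\bar w=w^*$, again $\rho=c$ on $K$.
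- Otherwise $\bar w_z=0$ by (P3). Then $\rho$ is the maximum throughout $K$, and the clock is within distance $21$ of the rectangle.

In each case $\rho$ is $1$-Lipschitz on $K$ and the term for $c$ is $-\mathrm{sgn}\,\rho$. By (F2), $|\rho|\le1$ on $K$. Thus (A0) and (A1) do not fire.

*Neighbouring stages.* Suppose the clock of $x^0$ is within distance $5$ of another stage $t'$. By the location of the clock just established, $t'$ is unique, and either $|t-t'|=1$ or $\{t,t'\}=\{0,T+1\}$.

Let $u$ be the state at which stage $t$ meets stage $t'$. Explicitly, $u=a_t$, except that entry $j_t$ is replaced by $\beta_t(a_t)$ if stage $t$ has a move and $t'=t+1$. On $K$ we have $\|\pi_t-u\|_\infty\le7$. Hence $\|w-u\|_\infty\le29$ and $\bar w=u$.

We claim that, on $K$, $\|\pi_{t'}-u\|_\infty\le7$, and $a_{t'}\in C_{t'-1}$ if $t'\ge0$.

- For consecutive $t,t'\ge0$ this follows from (P1), or from (P2) because $u$ is not a solution state.
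- If $\{t,t'\}=\{0,T+1\}$, then $c$ is close to $-H$. So $u_z=0$ and $u\in C_T\subset C_0$.
- If $t'=-1$, then $\theta$ is close to $-2H$, which forces $u=w^*$.

If there is no neighbouring stage, put $u=\pi_t(x^0)$.

In all cases, every target of a stage within distance $4$ of $K$ is within $7$ of $u$, and no alarm (A3) fires. By (F3), $\|w-u\|_\infty\le8$ on $K$. So $w$ is within $15$ of all these targets, and no alarm (A2) fires. This is the required contradiction.

Therefore rounding the word coordinates of $x^0$ gives a solution state. ∎

## 4. Games that implement linear responses

A player's payoff from a pure strategy cannot depend on her own mixed strategy. However, if the expected totals are held at known values, she can infer her own probabilities from the others' expected counts. The next lemma enforces this in every equilibrium.

**Lemma 5.** Let $V,R$ be disjoint sets of moderate size, with a tame map $L_i$ into $\mathbb R^m$ for each $i\in V\cup R$. Let $\tau\in\mathbb Q^m$ and $\varepsilon>0$ satisfy $\varepsilon<\min_a\tau_a$ and $\sum_a\tau_a\le1/10$, with $1/\varepsilon$ moderate.

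In moderate time one can construct a $k$-strategy anonymous game and a number $\varepsilon^*>0$, with $1/\varepsilon^*$ moderate, having the following property. The players include $V$, $R$ and a set of *dust* players. In an $\varepsilon^*$-well-supported equilibrium, let $p_{i,a}$ be the probability that $i$ plays $a\in\{1,\dots,m\}$, and put
$$F=\prod_{i\in V\cup R\cup\mathrm{dust}}(1+p_i\cdot t),\qquad \rho_i=L_i(F_{-i}).$$
Then, for each $a$:

1. $\sum_{i\in V\cup R\cup\mathrm{dust}}p_{i,a}=\tau_a\pm\varepsilon$, and $p_{i,a}\le\varepsilon$ for each dust player.
2. Let $U=R$ or $U=R\cup V$. If $\sum_{i\in U}(\rho_{i,a})_+\le\tau_a-\varepsilon$, then $p_{i,a}=(\rho_{i,a})_+\pm\varepsilon$ for all $i\in U$.

**Proof.** *Players.* Take $\lceil2/\varepsilon\rceil$ dust players, each with $L_i(P)=(\varepsilon/2)P(0)\mathbf 1$. Add one *enforcer* for each $a\in\{1,\dots,m\}$. These players, together with $V\cup R$, are the *main* players. Let $n_0$ be their number and put $\zeta=\varepsilon/(100n_0)$. For each $a$, add $n_0$ *controllers* of type $a$.

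The *default* strategy is $0$ for a main player and $a$ for a controller of type $a$. Let $Y_a$ be the number of players choosing $a$, minus $n_0$. Let $Y^i$ be the value that the vector $Y$ would have if $i$ chose her default. It is a function of the counts of the other players.

*Payoffs.* Choose $D=O(d)$ with $\max_i\|L_i\|\sum_{j>D}2^j/j!\le\zeta$. For $y\in\mathbb Z^m$, put
$$\ell_i(y)=L_i\Big(\prod_a(1+t_a)^{y_a}\Big)$$
if $y\ge0$ and $|y|_1\le D$, and $\ell_i(y)=0$ otherwise. Defaults pay $0$. The other payoffs are:

| Player | Strategy | Payoff |
|---|---|---|
| controller of type $a$ | $0$ | $Y^i_a-\tau_a$ |
| enforcer for $a$ | $a$ | $1-J_i\mathbf 1[Y^i_a<0]$ |
| any other main player | any $a\neq0$ | $Y^i_a-\tau_a+\ell_{i,a}(Y^i)-J_i\mathbf 1[Y^i_a<0]$ |

All remaining strategies of controllers and enforcers pay $-1$. The penalty $J_i$ equals $J^4$ for enforcers, $J^3$ for dust, $J^2$ for $V$, and $J$ for $R$.

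Let $H\ge1$ be a moderate bound on all $|\ell_{i,a}|$ and on the absolute values of all payoffs without their penalty terms. Choose a moderate $J$ so that $\omega=2H/J$ satisfies $10mn_0H\omega\le\zeta$.

We analyse a $\zeta$-well-supported equilibrium. Rescaling the payoffs into $[0,1]$ then defines $\varepsilon^*$. The strategies that always pay $-1$ are never used. Fix $a$, and let $S_a=\sum_{i\text{ main}}p_{i,a}$. Call a main player *active* if $p_{i,a}>0$.

*Step 1: $\mathbb EY_a\le\tau_a+\zeta$ and $S_a\ge\tau_a-\zeta$.*

If some controller $i$ of type $a$ uses $a$, then $\mathbb EY_a\le\mathbb EY_a^i\le\tau_a+\zeta$. If none does, then $Y_a\le0$. This proves the first inequality.

Suppose no controller of type $a$ uses $0$. Then the enforcer for $a$ faces no penalty and plays $a$ surely. This gives $Y_a\ge1$, contradicting the first inequality. So some controller $i$ of type $a$ uses $0$, and $S_a\ge\mathbb EY_a^i\ge\tau_a-\zeta>0$.

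*Step 2: controllers rarely leave their default.*

For main $i$, put $q_i=\Pr[Y_a^i<0]$. An active player satisfies
$$J_iq_i\le2H,\qquad\text{and hence}\qquad q_i\le\omega. \tag{2}$$
Some player is active, so $\Pr[Y_a<0]\le\omega$. Since $Y_a\ge-n_0$, we also have
$$\Pr[Y_a\ge1]\le\mathbb EY_a+n_0\omega\le1/5.$$
Thus $\Pr[Y_a=0]\ge3/4$. For active $i$ we have $\Pr[Y_a=0]\le1-p_{i,a}+q_i$, so $p_{i,a}\le1/2$. By independence,
$$\tfrac12\le\mathbb E(-1)^{Y_a}\le\prod_{i\text{ main}}|1-2p_{i,a}|\le\prod_{i\text{ main}}(1-p_{i,a}).$$
So with probability at least $1/2$, no main player chooses $a$.

Let $\beta_a$ be the probability that some controller of type $a$ chooses $0$. It follows that
$$\beta_a/2\le q_i\le\beta_a\quad\text{for every main }i. \tag{3}$$
By (2), $\beta_a\le2\omega$. Hence $0\le S_a-\mathbb EY_a\le n_0\beta_a\le\zeta$, and both $S_a$ and $\mathbb EY_a$ equal $\tau_a\pm2\zeta$.

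*Step 3: responses.*

For now, include the enforcers in $F$. The main players have total mass at most $1/5$, so each of them uses strategy $0$.

Except with probability $2m\omega$, the vector $Y^i$ equals the count vector $\tilde Y$ of the other main players. This vector satisfies
$$\mathbb E\prod_a(1+t_a)^{\tilde Y_a}=F_{-i},\qquad \Pr[|\tilde Y|_1=j]\le1/j!.$$
Therefore $\mathbb E\ell_{i,a}(Y^i)=\rho_{i,a}\pm2\zeta$ for each main player other than an enforcer. Her expected payoff from $a$ is then
$$\rho_{i,a}-p_{i,a}-J_iq_i\pm4\zeta.$$
This payoff is at most $\zeta$, and it is at least $-\zeta$ if she is active. Consequently
$$p_{i,a}=(\rho_{i,a}-J_iq_i)_+\pm5\zeta. \tag{4}$$
If some active $j$ has $J_j>J_i$, then (2) and (3) give $J_iq_i\le2\omega\le\zeta$. In that case
$$p_{i,a}=(\rho_{i,a})_+\pm6\zeta. \tag{5}$$

If the enforcer were active, (5) would give the dust a total probability of at least $1-6n_0\zeta>S_a$ on strategy $a$. So enforcers play $0$ surely and contribute nothing to $F$. Part 1 now follows from Step 2 and (4).

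Under the assumption of part 2, (4) gives
$$\sum_{i\in U}p_{i,a}\le\tau_a-\varepsilon+5n_0\zeta<S_a.$$
So some main player outside $U$ is active. Her penalty exceeds those of all players in $U$, and (5) applies. ∎

## 5. Broadcasting a polynomial

The next lemma adds a layer of *relay* players. They sit near fixed positions $g_i$, and their small displacements write a polynomial $X$ into a band of high-degree coefficients. Players of much smaller mass hardly affect that band, so they can read from it.

**Lemma 6.** Put $c=6m+19$. Let $\sigma=d^{-a}$ for a constant integer $a\ge c$. Let $\mathcal X$ be a tame map into polynomials of degree at most $md$, and let $W\ge1$ be moderate. One can construct:

- a set $R$ of size $d^{O(1)}$, and vectors $g_i\ge\sigma^2\mathbf 1$ for $i\in R$, of total mass at most $\sigma$;
- scalar tame maps $K_i$ with $\sum_i\|K_i\|\le1/W$;
- tame maps $\mathcal D_0,\mathcal D_1$ with $\|\mathcal D_0\|\le2$;
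- a number $\delta>0$ with $1/\delta$ moderate.

They have the following property. Let $A$ be a polynomial with $\|A\|\le2$, and put $X=\mathcal X(A)$. Let $p_i\ge0$, $i\in R$, have mass at most $1/2$, and put $\Pi=\prod_{i\in R}(1+p_i\cdot t)$. Suppose that
$$\big\|p_i-g_i-K_i(A\Pi_{-i})\,\mathbf e_1\big\|_\infty\le\delta\quad\text{for all }i\in R, \tag{6}$$
where $\mathbf e_1$ is the first unit vector. Then every polynomial $Y$ with $\|Y\|_{\sigma^{-c}}\le W$ satisfies
$$\|\mathcal D_0(Y\Pi)-Y\|\le1/W,\qquad\|\mathcal D_1(Y\Pi)-XY\|\le1/W.$$

**Proof.** Let $D$ be a large constant multiple of $d$, with $D>md$. Take $R=\{1,\dots,2D\}^m$ and $g_i=\sigma^2i$. For large $d$ the total mass is at most $\sigma$. Put $G=\prod_i(1+g_i\cdot t)$.

*Interpolation.* Let $c_0=2m+5$. We claim that there are linear forms $\xi_i$ on polynomials $P$ of degree less than $2D$ such that
$$\sum_i\frac{\xi_i(P)}{1+g_i\cdot t}\equiv P\pmod{\text{degree}\ge2D},\qquad\sum_i|\xi_i(P)|\le\sigma^{-c_0D}\|P\|. \tag{7}$$
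Comparing coefficients, the congruence asks that, for $|\gamma|<2D$,
$$\sum_i\xi_i\, i^\gamma=z_\gamma,\qquad\text{where } z_\gamma=(-\sigma^2)^{-|\gamma|}\frac{\gamma!}{|\gamma|!}P_\gamma .$$
Set $z_\gamma=0$ for the other $\gamma\in\{0,\dots,2D-1\}^m$. Define $\xi_i$ by applying the functional $y^\gamma\mapsto z_\gamma$ to the tensor Lagrange polynomial of the grid point $i$. This solves the equations. The Lagrange polynomials have coefficients of absolute value at most $((2D+1)!)^m\le\sigma^{-2mD}$. Together with $\sum|z_\gamma|\le\sigma^{-4D}\|P\|$ and $|R|\le\sigma^{-D}$, this proves (7).

*Construction.* Put $\Theta=\sigma^{-(c_0+1)D}$, $\eta=\Theta^{-3}$ and $\delta=\eta^2$. Define
$$K_i(P)=\eta\,\xi_i\big(t_1^{D-1}\,\mathcal X(P/G_{-i})\big).$$
If $D/d$ is large, then (1) and (7) give $\sum_i\|K_i\|\le\eta\Theta\le1/W$.

Let $\mathcal D_0(P)$ be the part of $P/G$ of degree less than $D$. To obtain $\mathcal D_1(P)$, keep the monomials of $P/G$ that have degree less than $2D$ and are divisible by $t_1^D$, and divide them by $\eta t_1^D$.

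*Analysis.* Below, $O(\cdot)$ bounds the norm $\|\cdot\|$, with constants depending only on $m$. Put $u_i=p_i-g_i$. By (6), $\sum_i|u_i|_1=O(\eta\Theta)$. Hence
$$\frac\Pi G=\prod_i\Big(1+\frac{u_i\cdot t}{1+g_i\cdot t}\Big)=1+\sum_i\frac{u_i\cdot t}{1+g_i\cdot t}+O(\eta^2\Theta^2).$$
For the same reason, $\Pi/G$ and every $\Pi_{-i}/G_{-i}$ equal $1+O(\eta\Theta)$.

We may therefore replace $K_i(A\Pi_{-i})$ in (6) by $K_i(AG_{-i})=\eta\,\xi_i(t_1^{D-1}X)$, with total error $O(\eta^2\Theta^2)=O(\eta/\Theta)$ over all $i$. By (7),
$$\Pi/G\equiv1+\eta\, t_1^DX+O(\eta/\Theta)\pmod{\text{degree}\ge2D}.$$

Multiply by $Y$. The difference $\mathcal D_1(Y\Pi)-XY$ has three sources:

- the part of $Y$ of degree at least $D$, which contributes at most $\eta^{-1}\sigma^{cD}W=\sigma^DW$, since $c=3c_0+4$;
- the part of $XY$ of degree at least $D$, which contributes at most $\sigma^{c(D-md)}\|X\|W$;
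- the error term, which contributes $O(W/\Theta)$.

Similarly, $\|\mathcal D_0(Y\Pi)-Y\|\le\sigma^{cD}W+O(W\eta\Theta)$. The moderate bounds $W$ and $\|X\|\le2\|\mathcal X\|$ do not depend on $D$. So both errors are at most $1/W$ when $D/d$ is a large enough constant. ∎

## 6. Encoding the equations in power sums

Let $d=\lceil C(s/\log s)^{1/k}\rceil$ for a large constant $C$, and let $b=\lceil d\log d\rceil$. Put
$$\mathcal B=\{0,\dots,d\}^m\setminus\{0\},\qquad\mathcal A=\{\alpha\in\mathcal B:|\alpha|\ge2\},$$
ordered coordinatewise.

Apply Proposition 4. Then $N\le|\mathcal A|$, the bound $B$ is moderate, and there are $d^{O(1)}$ terms. Add dummy variables, with $f_j$ equal to $-x_j$ clipped to $[-1,1]$, so that the variables can be indexed by $\mathcal A$. Let $\mathcal T$ be the collection of all terms. Regard each term as a function of exactly $r=2q$ coordinates, called its *scope*.

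### 6.1 Test polynomials

Let $P_\alpha$ be the tensor products of the shifted Legendre polynomials on $[0,1]^m$. They have positive leading coefficients, and all their coefficients are $2^{O(d)}$ in absolute value. On $[0,1]^m$ they satisfy
$$|P_\alpha|\le1,\qquad \nu_\alpha\int P_\alpha P_\beta=\mathbf 1[\alpha=\beta],\qquad\text{where }\nu_\alpha=\prod_a(2\alpha_a+1).$$

For $\alpha\in\mathcal A$, let $\psi_\alpha$ be $P_\alpha$ with its monomials of degree at most $1$ deleted. With $E=\sum_ay_a\partial_{y_a}$, define
$$\varphi_\alpha=(E+1)\cdots(E+q)\,\psi_\alpha=\sum_{\gamma\in\mathcal A,\ \gamma\le\alpha}\varphi_{\alpha\gamma}\,y^\gamma .$$
Then $\varphi_{\alpha\alpha}>0$.

Markov's inequality states that $\max_{[0,1]}|p'|\le2d^2\max_{[0,1]}|p|$ for polynomials of degree at most $d$. Applying it in each variable bounds $\varphi_\alpha$ and its first and second derivatives by $d^{O(1)}$ on $[0,1]^m$. In particular,
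$$|\varphi_\alpha(y)|\le d^{O(1)}|y|_1^2\quad\text{on }[0,1]^m. \tag{8}$$

For $j\ge1$ we have $\int_{\mathbb R^{2q}}(1-|u|_2^2)_+^j\,du=\pi^q/((j+1)\cdots(j+q))$. Also, $P_\alpha$ is orthogonal to affine functions when $\alpha\in\mathcal A$. Hence, for $\alpha,\beta\in\mathcal A$,
$$\int_{\mathbb R^{r}}\varphi_\beta\big(h(1-|u|_2^2)_+\big)\,du=\pi^q\psi_\beta(h),\qquad\nu_\alpha\int P_\alpha\psi_\beta=\mathbf 1[\alpha=\beta]. \tag{9}$$

### 6.2 Bumps

Let $M$ be a large fixed power of $d$, and let $\Gamma=2(2d+1)^m$. Consider a term $T$ of $f_\alpha$ with scope $I$, a centre $z\in(\frac1M\mathbb Z)^I$, and a height $h\in\{0,\frac1M,\dots,1-\frac1M\}^m$. For each such triple, create
$$\Big\lceil M\big(\Gamma+T(z/M)\,\nu_\alpha P_\alpha(h)\big)\Big\rceil\ \ge0$$
identical *bumps*. The ideal position of such a bump $v$ at $x\in\mathbb R^{\mathcal A}$ is
$$y_v(x)=h\,(1-|x_I-z|_2^2)_+ .$$
Call $v$ *near* $x$ if $|x_I-z|_2<2$. For every $x$, the number of near bumps is at most
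$$Q=|\mathcal T|\,(4M+1)^rM^m(2M\Gamma+1)=d^{O(1)}.$$

Let $Z$ be an integer within $1$ of $\pi^qM^{1+m+r}$. Define target power sums by
$$S^*_\gamma=\frac{Z\,|\mathcal T|\,\Gamma\int_{[0,1]^m}h^\gamma\,dh}{(|\gamma|+1)\cdots(|\gamma|+q)}\quad(\gamma\in\mathcal A),\qquad S^*_\gamma=4Q\quad(|\gamma|=1).$$
They are rational and at most $d^{O(1)}$.

**Lemma 7.** Suppose that $M$ is a large enough power of $d$. Let $x\in\mathbb R^{\mathcal A}$, and for each bump $v$ near $x$ let $y_v\ge0$ satisfy $\|y_v-y_v(x)\|_\infty\le1/M$. Then, for all $\beta\in\mathcal A$,
$$\sum_{v\text{ near }x}\varphi_\beta(y_v)-\sum_\gamma\varphi_{\beta\gamma}S^*_\gamma=Zf_\beta(x/M)\pm Z/4 .$$

**Proof.** All the $y_v$ lie in $[0,1]^m$. Divide the first sum by $Z$, and make the following changes:

- replace $y_v$ by $y_v(x)$;
- drop the ceilings in the multiplicities;
- replace $T(z/M)$ by $T(x_I/M)$;
- replace the sums over $z$ and $h$ by integrals, and $Z$ by $\pi^qM^{1+m+r}$.

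Each change costs at most $d^{O(1)}/M$, with an exponent independent of $M$. For the first three, use $Q/Z\le d^{O(1)}$ and the Lipschitz bounds on $\varphi_\beta$ and $T$. For the last, the integrand is $d^{O(1)}$-Lipschitz and is supported on a unit ball times $[0,1]^m$.

By (9), the result is
$$\sum_{\alpha}\ \sum_{T\text{ a term of }f_\alpha}\int\big(\Gamma+T(x_I/M)\nu_\alpha P_\alpha(h)\big)\psi_\beta(h)\,dh=|\mathcal T|\,\Gamma\!\int\psi_\beta+f_\beta(x/M).$$
The definition of $S^*$ gives $\sum_\gamma\varphi_{\beta\gamma}S^*_\gamma=Z|\mathcal T|\Gamma\int\psi_\beta$. Choose $M$ so that the total error is at most $1/4$. ∎

### 6.3 Coefficients and power sums

Payoffs are linear in the coefficients of a generating polynomial, whereas Lemma 7 concerns power sums. The game never has to convert one into the other, because the relation between them is triangular.

Put $\kappa_\gamma=(-1)^{|\gamma|-1}(|\gamma|-1)!/\gamma!$, so that $\log(1+y\cdot t)=\sum_{\gamma\ne0}\kappa_\gamma y^\gamma t^\gamma$.

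**Lemma 8.** There is a moderate integer $\Lambda\ge\max_\alpha\varphi_{\alpha\alpha}$ with the following property. Suppose that real numbers $\Delta_\gamma,e_\gamma$ $(\gamma\in\mathcal B)$ satisfy
$$\exp\Big(\sum_\gamma\kappa_\gamma\Delta_\gamma t^\gamma\Big)\equiv1+\sum_\gamma\kappa_\gamma e_\gamma t^\gamma\pmod{t_1^{d+1},\dots,t_m^{d+1}}.$$
Let $\alpha\in\mathcal A$. If $|e_\gamma|\le1/\Lambda$ for all $\gamma\in\mathcal B$ with $\gamma<\alpha$, then
$$\sum_\gamma\varphi_{\alpha\gamma}\Delta_\gamma=\varphi_{\alpha\alpha}e_\alpha\pm1 .$$

**Proof.** Take logarithms. Then $\kappa_\gamma(\Delta_\gamma-e_\gamma)$ is a sum of terms $\pm j^{-1}\prod_{l=1}^j\kappa_{\gamma_l}e_{\gamma_l}$, one for each ordered decomposition $\gamma=\gamma_1+\dots+\gamma_j$ into $j\ge2$ nonzero parts.

There are at most $md$ parts, each with at most $(d+1)^m$ choices, so the number of decompositions is moderate. Also $1/(md)\le|\kappa_\gamma|\le m^{|\gamma|}$.

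Hence $\sum_\gamma\varphi_{\alpha\gamma}\Delta_\gamma-\varphi_{\alpha\alpha}e_\alpha$ is a polynomial in the $e_\gamma$ with $\gamma<\alpha$. It has no constant term, and the sum of the absolute values of its coefficients is moderate. Take $\Lambda$ to exceed all these sums and all $\varphi_{\alpha\alpha}$. ∎

## 7. Proof of Theorem 1

### 7.1 The game

The numbers $M,Q,Z,\Lambda$ are fixed by Section 6. We make the remaining choices in the following order.

**Scales.** With $c$ from Lemma 6, put
$$\sigma_2=d^{-a},\qquad\sigma_1=\sigma_2^{\,c},\qquad\sigma_0=\sigma_1^{\,c},\qquad\lambda=\sigma_0/(4Q).$$
The constant $a\ge c$ is large enough that $e^{2m\sigma_0}\le1+M^{-2}$.

**The encoded point.** For a power series $P$, define
$$e_\gamma(P)=\kappa_\gamma^{-1}\,[t^\gamma]\Big(P(t/\lambda)\exp\Big(-\sum_{\beta\in\mathcal B}\kappa_\beta S^*_\beta t^\beta\Big)\Big)\quad(\gamma\in\mathcal B),$$
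$$x_\alpha(P)=MB\Lambda\,e_\alpha(P)\quad(\alpha\in\mathcal A).$$
These maps are tame, because $1/\lambda$ and the $S^*_\beta$ are $d^{O(1)}$ and only degrees up to $md$ are involved.

By tensor Lagrange interpolation on $\{0,1/d,\dots,1\}^m$, there is a tame map $\mathcal X$, into polynomials of degree at most $md$, with
$$\mathcal X(P)(\alpha/d)=x_\alpha(P)\quad\text{for all }\alpha\in\mathcal A.$$

Let $B_1$ be a moderate bound on all $|x_\alpha(P)|$ for $\|P\|\le2$. Let $V$ be the set of bumps whose centres satisfy $\|z\|_\infty\le B_1+2$. Since $r$ is constant, $|V|$ is moderate.

**Two relay layers.** Choose a sufficiently large moderate $W_1$, and apply Lemma 6 to $(\sigma_1,\mathcal X,W_1)$. Call the output $R_1,\ g_i,\ K_i,\ \mathcal D_0,\ \mathcal D_1,\ \delta_1$.

Next choose a moderate $W_2\ge W_1$, sufficiently large in terms of that output. Apply Lemma 6 to $(\sigma_2,\mathcal X\mathcal D_0,W_2)$, and call the output $R_2,\ g_i,\ K_i,\ \mathcal D'_0,\ \mathcal D'_1,\ \delta_2$.

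Let $R$ be the disjoint union of $R_1$ and $R_2$, and put
$$\mathcal R_0=\mathcal D_0\mathcal D_0',\qquad\mathcal R_1=\mathcal D_1\mathcal D_0',\qquad\mathcal R_2=\mathcal D_1\mathcal D_1'.$$

**Responses.** For relay players, define
$$L_i(P)=P(0)g_i+K_i(P)\,\mathbf e_1\quad(i\in R_2),$$
$$L_i(P)=P(0)g_i+K_i(\mathcal D_0'P)\,\mathbf e_1\quad(i\in R_1).$$
For a bump $v\in V$ with scope $I$, centre $z$ and height $h$, define
$$L_v(P)=\lambda h\Big(P(0)-\sum_{\beta\in I}\big(\mathcal R_2P-2z_\beta\mathcal R_1P+z_\beta^2\mathcal R_0P\big)(\beta/d)\Big).$$

Finally, put $\tau=\sigma_0\mathbf 1+\sum_{i\in R}g_i$. Apply Lemma 5 with an accuracy $\varepsilon_0$ that is sufficiently small in terms of all previous choices, with $1/\varepsilon_0$ moderate. This gives the game $G$ and the number $\varepsilon^*$.

Every requirement below on $W_1$, $W_2$ or $1/\varepsilon_0$ is a moderate lower bound that depends only on quantities chosen earlier.

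### 7.2 Every well-supported equilibrium yields a solution

Fix an $\varepsilon^*$-well-supported equilibrium. Write $F=A\,\Pi_1\Pi_2$, where $A$ is the product over $V$ and the dust, and $\Pi_j$ is the product over $R_j$. By Lemma 5(1) and (1), every subproduct of $F$ has norm at most $2$. Put
$$x=(x_\alpha(A))_{\alpha\in\mathcal A},\qquad X=\mathcal X(A).$$
Then $\|x\|_\infty\le B_1$, so all bumps near $x$ belong to $V$.

**Step 1: the relay players follow their responses.** The norm bounds in Lemma 6 give
$$\sum_{i\in R}|\rho_i-g_i|_1\le4/W_1+2/W_2\le6/W_1 .$$
For large $W_1$, these responses are nonnegative, and Lemma 5(2) applies with $U=R$. Thus $\|p_i-\rho_i\|_\infty\le\varepsilon_0$ for $i\in R$. By Lemma 5(1), for small $\varepsilon_0$,
$$\sum_{v\in V\cup\mathrm{dust}}p_{v,a}=\sigma_0\pm7/W_1\quad\text{for every }a. \tag{10}$$
In particular, the mass in $A$ is at most $2m\sigma_0\le\sigma_1$, and the mass in $\Pi_1$ is at most $2\sigma_1$. By (1):

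- every subproduct $Y$ of $A$ has $\|Y\|_{1/\sigma_0}\le e^{2m}$;
- every subproduct $Y$ of $A\Pi_1$ has $\|Y\|_{1/\sigma_1}\le e^3$.

**Step 2: the bumps read $X$ and $X^2$.** Take $\varepsilon_0\le\delta_2$. Then the second layer satisfies (6), with $A\Pi_1$ in place of $A$. Put $X'=\mathcal X\mathcal D_0(A\Pi_1)$. For every subproduct $Y$ of $A\Pi_1$, Lemma 6 gives
$$\|\mathcal D_0'(Y\Pi_2)-Y\|\le1/W_2,\qquad\|\mathcal D'_1(Y\Pi_2)-X'Y\|\le1/W_2. \tag{11}$$

Apply (11) to $Y=A(\Pi_1)_{-i}$ for $i\in R_1$. Provided $\varepsilon_0+1/W_2\le\delta_1$, it shows that the first layer also satisfies (6). Lemma 6 for the first layer, with $Y=A$, then gives
$$\|X'-X\|\le\|\mathcal X\|/W_1.$$

For $v\in V$, the first-layer conclusion also applies to $Y=A_{-v}$ and to $Y=X'A_{-v}$. Indeed,
$$\|X'A_{-v}\|_{1/\sigma_0}\le3\|\mathcal X\|\,\sigma_0^{-md}e^{2m}\le W_1$$
for large $W_1$. Combine these conclusions with (11) for $Y=A_{-v}\Pi_1$. For $j=0,1,2$ we get
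$$\|\mathcal R_jF_{-v}-X^jA_{-v}\|=O\Big(\frac{1+\|\mathcal X\|^2}{W_1}+\frac{1+\|\mathcal D_1\|}{W_2}\Big).$$
For example, $\mathcal D_1'F_{-v}$ approximates $X'A_{-v}\Pi_1$, and applying $\mathcal D_1$ to the latter approximates $XX'A_{-v}$.

Choosing first $W_1$ and then $W_2$ large makes this error at most $1/(rM^2(B_1+3)^2)$. Evaluation at a point of $[0,1]^m$ has norm at most $1$. Therefore
$$\rho_v=\lambda h\Big(1-\sum_{\beta\in I}A_{-v}(\beta/d)\,(x_\beta-z_\beta)^2\pm M^{-2}\Big),\qquad1\le A_{-v}(\beta/d)\le1+M^{-2}. \tag{12}$$

**Step 3: the bumps take their ideal positions.** By (12), $\rho_v\le0$ unless $v$ is near $x$, and always $\rho_v\le2\lambda\mathbf 1$. So
$$\sum_{v\in V}(\rho_{v,a})_+\le2\lambda Q=\sigma_0/2.$$
Hence Lemma 5(2) applies with $U=R\cup V$.

Put $y_v=p_v/\lambda$ for $v\in V\cup\mathrm{dust}$. By (12), a near bump satisfies
$$\|y_v-y_v(x)\|_\infty\le5M^{-2}+\varepsilon_0/\lambda\le1/M.$$
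All other $y_v$ have entries at most $\varepsilon_0/\lambda$, and their total mass is at most $8mQ$. By (8), for small $\varepsilon_0$ they contribute at most $1$ in absolute value to each sum $\sum_v\varphi_\alpha(y_v)$.

Define $\Delta_\gamma=\sum_{v\in V\cup\mathrm{dust}}y_v^\gamma-S^*_\gamma$. Lemma 7 now gives
$$\sum_\gamma\varphi_{\alpha\gamma}\Delta_\gamma=Zf_\alpha(x/M)\pm Z/3\qquad(\alpha\in\mathcal A). \tag{13}$$

**Step 4: $x/M$ is an approximate zero of $f$.** Since $A(t/\lambda)=\prod_v(1+y_v\cdot t)$, the numbers $\Delta_\gamma$ and $e_\gamma=e_\gamma(A)$ are related as in Lemma 8.

For $|\gamma|=1$ we have $e_\gamma=\Delta_\gamma$. By (10) and $\sigma_0/\lambda=4Q$, this has absolute value at most $7/(\lambda W_1)$, which is at most $1/\Lambda$ for large $W_1$. For $\gamma\in\mathcal A$, the inequality $|e_\gamma|<1/\Lambda$ is equivalent to $|x_\gamma|<MB$.

Suppose that $|x_\alpha|\ge MB$ for some $\alpha$, and take a minimal such $\alpha$. Lemma 8 and (13) give
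$$\varphi_{\alpha\alpha}e_\alpha=Zf_\alpha(x/M)\pm(Z/3+1). \tag{14}$$
The left side has the sign of $x_\alpha$. By Proposition 4(2), $f_\alpha(x/M)$ has the opposite sign and absolute value at least $1$. This contradicts (14).

So $|e_\gamma|\le1/\Lambda$ for all $\gamma$. Then (14) holds for every $\alpha$, and its left side has absolute value at most $1$. Hence
$$\|f(x/M)\|_\infty\le1/3+2/Z<1.$$
The point $x$ is computable from the equilibrium in polynomial time, and Proposition 4(3) yields a solution.

### 7.3 Approximate equilibria and size

We use the standard conversion to well-supported equilibria (see [CDO15]). Let $n$ be the number of players, and take $\varepsilon=d^{-C'd}\le(\varepsilon^*)^2/(8n)$ for a constant $C'$.

In an $\varepsilon$-Nash equilibrium, each player puts probability at most $2\varepsilon/\varepsilon^*$ on strategies more than $\varepsilon^*/2$ below her best response. Move this probability to a best response. The expected payoff of any pure strategy changes by at most $2n\varepsilon/\varepsilon^*\le\varepsilon^*/4$, so the new profile is $\varepsilon^*$-well-supported. Expected payoffs are computable in polynomial time by dynamic programming over the counts.

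The number of players is moderate, the tables have $O(n^k)$ entries, and each entry has $d^{O(1)}$ bits. So the construction time, $|G|$ and $1/\varepsilon$ are $\exp(O(d\log d))$. Since $d\log d=O(s^{1/k}(\log s)^{1-1/k})$, Theorem 1 follows. ∎

## 8. Proofs of the corollaries

Let $L=\log(1/\varepsilon)=\Theta(d\log d)$ for the instances above. Then
$$\log|G|=O(L),\qquad L^k/(\log L)^{k-1}=\Theta(s).$$
Composing the hypothetical algorithm with Theorem 1 gives Corollary 2(1) and Corollary 3(1).

An FPTAS for $k$ strategies would solve End-of-Line in time $\exp(O(s^{1/k}\log s))$. Every problem in PPAD reduces to End-of-Line with polynomial blow-up. Taking $k$ large gives Corollary 3(2).

For Corollary 2(2), we pad the game; compare [CDS17]. Let $G$ have $n_1$ players, and add dummy players until there are $n=n_1+\lceil(3/\varepsilon)^{1/\delta}\rceil$ in total. A dummy receives $1$ for strategy $0$ and $0$ otherwise. An original player subtracts $n-n_1$ from the count of strategy $0$ and uses her old payoff. She receives $0$ if that count becomes negative.

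In an $n^{-1-\delta}$-Nash equilibrium, each dummy leaves strategy $0$ with probability at most $n^{-1-\delta}$. So all dummies play $0$ with probability at least $1-n^{-\delta}$. The original players therefore form a $3n^{-\delta}$-Nash equilibrium of $G$, and $3n^{-\delta}\le\varepsilon$. Since $\log n=O(L)$, the lower bound follows as before. ∎
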